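# Frobenius liftings and toric fibrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Achinger, Witaszek and Zdanowicz conjectured that a smooth projective variety in characteristic $p$ which lifts modulo $p^2$ together with its Frobenius morphism is, up to a finite étale cover, a toric fibration over an ordinary abelian variety. We prove this in every dimension $n$ when $p\ge n$. We also prove it in all characteristics for Fano manifolds of Picard number one, and for varieties whose rational curves are all free.

## 0. Introduction

Let $X$ be a smooth connected projective variety over an algebraically closed field $k$ of characteristic $p>0$. We say that $X$ is *$F$-liftable* if it lifts to $W_2(k)$ together with its Frobenius morphism. Toric varieties and ordinary abelian varieties are the basic examples. Achinger, Witaszek and Zdanowicz conjectured in [AWZ1] that every $F$-liftable $X$ has a finite étale Galois cover which is a *toric fibration* over an ordinary abelian variety $A$. This means a variety $P\times^{\mathbb T}F$, where $P\to A$ is a torsor under a torus $\mathbb T$ and $F$ is a smooth projective toric variety for $\mathbb T$.

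The case $K_X\equiv0$ is due to Mehta and Srinivas [MS]. Many flag varieties were treated in [BTLM]. Homogeneous spaces, and Fano manifolds of Picard number one with nef tangent bundle, were treated in [AWZ1]; surfaces, and the Fano threefolds of the Mori–Mukai list, in [AWZ2]. To our knowledge the conjecture was open in every characteristic, even for Fano manifolds of Picard number one. Our results are the following.

**Theorem 0.1.** *Let $X$ be $F$-liftable of dimension $n$. Assume that $p\ge n$, or that every rational curve on $X$ is free. Then a finite étale Galois cover of $X$ is a toric fibration over an ordinary abelian variety. If moreover $X$ is simply connected or Fano, then $X$ is toric.*

**Theorem 0.2.** *In every characteristic, an $F$-liftable Fano manifold of Picard number one is a projective space.*

We do not settle the remaining cases with $p<n$. The inequality is used only to obtain the line bundle required in Section 5.

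Our method has some parallels with the scheme used by Abate, Bracci and Tovena [ABT] to compare an embedding with its normal bundle. They identify first order retractions with splittings of the conormal sequence, express these by adapted coordinates, and then climb from one order to the next by killing an explicit obstruction. A Frobenius lifting gives such a retraction, for a canonical first order thickening of $X$ (Section 1), and we use the corresponding splitting to define adapted valuations (Section 2). In Section 3 we cover $X$ by projective spaces with trivial normal bundle. Those through a general point turn out to be tangent, but in characteristic $p$ this does not force them to coincide. In Section 4 we kill the obstruction to passing from contact of order $p^e$ to contact of order $p^{e+1}$, and obtain a fibration. In Section 5 we diagonalize it. In Section 6 we find a submanifold having a neighbourhood isomorphic to its normal bundle, and conclude by induction.

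Several ideas are borrowed. The use of fixed forms along rational curves comes from [AWZ1]. Section 3 uses Shen's iterated quotients by foliations [Sh], and an argument on cuspidal curves inspired by Kebekus [Ke]. Invariant theory was applied to endomorphisms of projective bundles by Amerik [Am], and we combine it with Luna's slice construction [Lu]. Proposition 2.2 and Lemma 5.1 are analogous to the recent linearity theorems for totally invariant subvarieties [LM, MY], which we do not use.

## 1. Splittings of the Cartier sequence

Throughout, $q=p^e$. Let $X$ be a smooth variety of dimension $n$, with function field $L$ and separable closure $L^s$. We write $C$ for the Cartier operator.

**Definition 1.1.** A *splitting* on $X$ is a section of
$$0\to B^1\to Z^1\xrightarrow{\ C\ }\Omega^1\to0,$$
that is, an additive map $\xi\colon\Omega^1\to Z^1$ with $\xi(g\alpha)=g^p\xi(\alpha)$ and $C\xi=\mathrm{id}$. In particular $\xi(dg)-g^{p-1}dg$ is locally exact.

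**Remark 1.1.** This is the conormal sequence of $X$ in its square-zero thickening $\operatorname{Spec}W_2(\mathcal O_X)/p$. A Frobenius lifting $\tilde F$ gives the splitting $d\tilde F/p$; see [MS, Appendix]. We shall use nothing else about $\tilde F$.

Fix a splitting and extend it multiplicatively to all forms. If $\omega$ is a local generator of $\Omega^n$, then $\xi\omega=u\omega$ and $C(u\omega)=\omega$. So $u\notin\mathfrak m_x^{[p]}$ at every point $x$, closed or not, and
$$\operatorname{mult}_xu\le(p-1)\operatorname{codim}x.\tag{1.1}$$
Put $\Delta_X=\operatorname{div}u\in|(1-p)K_X|$ and $U_X=X\setminus\Delta_X$.

The formula $\tau(\alpha)\wedge\eta=C(\alpha\wedge\xi\eta)$, for $\eta$ of complementary degree, defines a $p^{-1}$-linear operator $\tau$ on each $\Omega^i$. It equals $C$ on closed forms. On functions we call it $\sigma$. We have $\sigma(1)=1$ and $\sigma^e(g)\omega=C^e(gu^{(q-1)/(p-1)}\omega)$. Hence for every $m$
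$$\sigma^e\bigl(\mathcal O(m\Delta_X)\bigr)\subset\mathcal O\qquad\text{for }e\gg0.\tag{1.2}$$

The solutions of $\xi\alpha=\alpha$ are called *fixed forms*; they constitute an étale $X$-scheme. We say that $\xi$ is bijective on a stable module if its linearization is. By Lang's theorem such a module is étale locally spanned by its fixed elements. In particular, the fixed forms over $L^s$ make up an $\mathbb F_p$-space $\Lambda$ of dimension $n$, whose subspaces correspond to the $\xi$-stable subspaces of $\Omega^1_{L^s}$.

Fixed forms are logarithmic. If the $d\log y_i$ are a basis of $\Lambda$, then the $y_i$ are a $p$-basis, and $\sigma(\sum_{0\le I_j<p}a_I^py^I)=a_0$. The operator $\tau$ acts by $\sigma$ on the coefficients of a form in this basis. The dual derivations $\theta_i$ are the *fixed vector fields*.

Splittings pull back along étale maps. If $Y\to Z$ is a $\mathbb P^r$-bundle (always in the étale sense), a splitting on $Y$ preserves $\Omega_Z^1$. It therefore induces splittings on $Z$ and on all geometric fibres, and $\sigma_Y$ extends $\sigma_Z$. The divisor $\Delta_Y$ is the sum of the pull-back of $\Delta_Z$ and of a divisor $\Delta_{Y/Z}$ which cuts out the divisor $\Delta$ of each fibre.

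**Lemma 1.1.** *Let $X$ be projective. Then $H^i(X,B^1)=0$ for all $i$. The splitting extends uniquely to any torsor $\mathcal T\to X$ under a split torus so that $(\xi-1)\,d\log w\in B^1_X$ for the local fibre coordinates $w$. The fixed forms on $\mathcal T$ are torus invariant.*

*Proof.* The map $\sigma$ splits $0\to\mathcal O\to F_*\mathcal O\to B^1\to0$. So Frobenius is injective, hence bijective, on $H^i(X,\mathcal O)$. If the $g_{ij}$ are the transition functions of $\mathcal T$, the obstruction to extending $\xi$ is the class of $(\xi-1)\,d\log g_{ij}$ in $H^1(B^1)$, and the ambiguity lies in $H^0(B^1)$. Finally, $\xi$ preserves the invariant forms. ∎

## 2. Adapted valuations

**Definition 2.1.** A divisorial valuation $v$ of $L$, with uniformizer $t$, is *adapted* if $\xi$ preserves the lattice $\Omega^1_{\mathcal O_v}(\log t)$. A prime divisor is *adapted* if its valuation is; it then has multiplicity $p-1$ in $\Delta_X$.

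We write $|\cdot|$ for the absolute value of $v$, or of a chosen extension of $v$.

**Lemma 2.1.** *A divisorial valuation $v$ is adapted if and only if $|\theta_ig|\le|g|$ for all $g\in L$ and all $i$. In this case:*

(i) *$\Lambda$ is unramified at $v$, and spans the logarithmic lattice over the strict henselization $L^{sh}$;*

(ii) *in $L^{sh}$ the monomials $y^I$, $0\le I_j<q$, are orthogonal over the $q$-th powers, and $v(\sigma g)\ge v(g)/p$;*

(iii) *if an open subset of $X$ is a $\mathbb P^r$-bundle over $Z$, then $v|_{k(Z)}$ is trivial or adapted.*

*Proof.* Let $\omega$ generate the logarithmic $n$-forms. Since $C$ preserves $t\mathcal O_v\omega$, we have $\xi\omega\notin t\mathcal O_v\omega$. So if $v$ is adapted, $\xi$ is bijective on the lattice. This gives (i), and the inequalities on $L^{sh}$. The projectors onto the eigenspaces of the $\theta_i$ are polynomials in the $\theta_i$ over $\mathbb F_p$. This gives (ii) for $q=p$, and then for all $q$ by iteration.

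Conversely, the inequalities say that the logarithmic lattice lies in the lattice spanned by $\Lambda$. Thus $\omega=a\bigwedge d\log y_i$ with $|a|\le1$, and $\xi\omega=a^{p-1}\omega$. Hence $|a|=1$, and the two lattices agree. For (iii), the fixed vector fields of $k(Z)$ are restrictions of those of $L$. ∎

**Proposition 2.2.** *Let $D\subset X$ be an adapted prime divisor. Then all formal branches of $D$ are smooth. Its normalization $\tilde D$ inherits a splitting, and on a branch $\{t=0\}$ the divisor $\Delta_{\tilde D}$ has equation $u/t^{p-1}$.*

*Proof.* At the generic point of $D$, choose a basis of $\Lambda$ with residues $1,0,\dots,0$. In this basis one sees that the restriction $\Omega_X^{n-1}\to\Omega^{n-1}_{k(D)}$ transforms $\tau$ into $C$. Let $R$ be the complete local ring of a branch at a closed point. It follows that the image $M$ of $\Omega_R^{n-1}$ in $\Omega^{n-1}_{\operatorname{Frac}R}$ is stable under $C$.

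Choose a real valuation $\nu$ of $\operatorname{Frac}R$, centred at the maximal ideal and with residue field $k$. For instance, extend a monomial valuation with rationally independent weights from a Noether normalization. Among the coordinates of $X$ choose $x_1,\dots,x_{n-1}$ so that $\eta=\bigwedge dx_i$ has least value. Then $N=M/\eta$ is a finite $R$-module with $R\subset N\subset\mathcal O_\nu$. So $N=k\oplus N_+$, with $\nu\ge\varepsilon>0$ on $N_+$.

Write $g\in N$ as $\sum_{0\le I_j<q}g_I^qx^I$. Since $g_I\eta=C^e(gx^{q-1-I}\eta)$, all the $g_I$ belong to $N$. Thus $g$ differs from a polynomial in $x$ by an element of value at least $q\varepsilon$. The coefficients of these polynomials are the residues of the Hasse derivatives of $g$. So the polynomials converge in $k[[x]]$, and their limit maps to $g$. Hence $k[[x]]\to R$ is onto, and $R$ is regular.

The other assertions follow from the $\xi$-stable sequence $0\to\Omega^1_D\to\Omega^1_X(\log D)|_D\to\mathcal O_D\to0$, on whose last term $\xi$ acts as Frobenius. ∎

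**Remark 2.1.** We record three consequences.

(a) Near the image of a point of $U_{\tilde D}$, the divisor $D$ is smooth, $\Delta_X=(p-1)D$, and $\xi$ is bijective on $\Omega^1(\log D)$.

(b) By (1.1), the sum of the other adapted divisors cuts a reduced divisor on $\tilde D$.

(c) An adapted prime divisor of $\mathbb P^r$ is a hyperplane. To see this, extend $\xi$ to $\mathbb A^{r+1}$ by Lemma 1.1 and consider the cone. By (1.1), no three such hyperplanes meet in codimension two.

Recall that a nonconstant map $c\colon\mathbb P^1\to X$ is *free* if $c^*T_X$ is nef.

**Proposition 2.3.** *Every rational curve meeting $U_X$ is free. If a dense set of points of a prime divisor $D$ lie on non-free rational curves, then $D$ is adapted.*

*Proof.* Let $c$ be non-free, and let $P\cong\mathcal O(a)^l$, with $a>0$, be the part of maximal degree of $c^*\Omega^1$. Taking jets of order $p-1$ of $\xi\alpha$ gives a linear map $F^*\Omega^1\to J^{p-1}(\Omega^1)$. The target has graded pieces $S^j\Omega^1\otimes\Omega^1$ for $j<p$, whose summands on $c$ have degree at most $(j+1)a$. So $F^*P$ is mapped into $S^{p-1}P\otimes P$. In particular $\operatorname{mult}_xu\ge l(p-1)$ at every point $x$ of the curve. This proves the first assertion.

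Let now $x$ be a smooth point of $D$ lying on no other component of $\Delta_X$. By (1.1) we have $l=1$, and the leading form of $u$ shows that $P_x$ is spanned by $dt$, where $t$ is an equation of $D$. Thus $\xi(dt)$ is a multiple of $t^{p-1}dt$ modulo $\mathfrak m_x^p$. As this holds on a dense subset of $D$, we get $\xi(dt)\in t^p\Omega^1(\log D)$. ∎

## 3. Webs of projective spaces

From now on $X$ is projective. In this section and the next we assume $U_X\ne X$, and fix a very ample divisor. Since $-(p-1)K_X$ is effective and nonzero, $X$ is covered by rational curves [MM], and so contains free ones. Let $d_0$ be their least degree. Let $X^+$ be the complement of the closure of the union of the non-free rational curves of degree at most $d_0$. By Proposition 2.3, $U_X\subset X^+$ and *every prime divisor contained in $X\setminus X^+$ is adapted*.

**Definition 3.1.** A *web* on $X$ is a $\mathbb P^r$-bundle $Y\to Z$, with $r\ge1$ and $Z$ connected, together with an étale map $\pi\colon Y\to X$ which is finite over $X^+$. The fibres of $Y\to Z$ are its *leaves*.

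**Proposition 3.1.** *Let $\mathcal K$ be a connected component of the space of free rational curves of degree $d_0$. There is a web whose lines form a dense subset of $\mathcal K$. The degree of $\pi$ is the number of connected components of the family of curves of $\mathcal K$ through a general point.*

*Proof.* We use the standard deformation theory in [Ko, Chapter II]. By minimality the curves of $\mathcal K$ are birational onto their images. The universal curve $\mathcal U$ is smooth over $X$. It is proper over $X^+$, because a component of a limit curve through a point of $X^+$ is free, and so has degree $d_0$.

Let $\bar Y$ be the normalization of $X$ in the algebraic closure of $L$ in $k(\mathcal U)$. It is étale over $X$ along the image of $\mathcal U$. For $y\in\bar Y$ over $X^+$, the fibre $\mathcal K_y$ of $\mathcal U\to\bar Y$ is smooth, connected and projective. Its dimension is $r-1$, where $r+1$ is the anticanonical degree of the curves.

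Let $\mathcal U_y\to\mathcal K_y$ be the corresponding family of pointed curves, $\Sigma$ its marked section, and $\mathcal L$ the conormal bundle of $\Sigma$. By bend-and-break, $\varphi\colon\mathcal U_y\to\bar Y$ is finite away from $\varphi^{-1}(y)$. A general hyperplane section of $X$ pulls back to a member of $|d_0(\Sigma+\mathcal L)|$ which misses $\Sigma$ and is finite over both $\mathcal K_y$ and $X$. Hence $\mathcal L$ is ample. The relative tangent bundle of $\mathcal U_y$ is $2\Sigma+\mathcal L$, so it has positive degree on every curve not contained in $\Sigma$.

*Step 1: a foliation.* In Steps 1 and 2 we consider only the curves meeting $U_X$. They sweep out an open set $Y_0\subset\bar Y$. We call a point of $Y_0$ *good* if it lies over $U_X$.

For such a curve $c$, the map $\xi$ is injective on $H^0(c^*\Omega^1)$, which is therefore spanned by fixed sections. A fixed section is a lift of $c$ to an étale $X$-scheme, so it deforms with $c$. With semicontinuity, this shows that the ample part $T^+$ of $c^*T$ has constant rank $s$.

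At a good point $y$, the annihilator of $T^+_y$ is spanned by fixed covectors. It has only finitely many possible values, so it is constant on $\mathcal K_y$. By descent along $\mathcal U\to Y_0$ we obtain:

$(*)$ *there is a subbundle $\mathcal F$ of rank $s$ of the tangent bundle which restricts to $T^+$ on every curve.*

*Step 2: $s\ge r$.* Suppose that $s<r$. On the curves, $\mathcal F$ is ample and $N=T/\mathcal F$ is trivial. So $\mathcal F$ is closed under brackets and $p$-th powers, and $N^*$ has local bases $dt_i$. Adjoining the $t_i^{1/p}$ defines a smooth purely inseparable cover $g\colon Y_1\to Y_0$, with
$$0\to\mathcal G\to T_{Y_1}\to g^*\mathcal F\to0,\qquad F^*\mathcal G\cong g^*N.$$
A map from a smooth variety to $Y_0$ lifts to $Y_1$, uniquely, exactly when it is tangent to $\mathcal F$. This applies to our curves and to $\varphi$. The lifted curves are free, and the spaces $\mathcal K_y$ are unchanged. We claim that $(*)$ holds on $Y_1$, with the same $s$.

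First, if $dc$ vanishes at a point, then so does the differential of the lift $c_1$. Indeed, mark another point of $c$, lying over a good point $y'$. In the $r$-fold $\mathcal U_{y'}$, the locus where the differential along the fibres vanishes is locally defined by $s<r$ equations. So it contains a complete curve $\Gamma\not\subset\Sigma$ through the given point. The bundle $\mathcal G$ is trivial on $\mathcal U_{y'}$, being trivial on the fibres and on $\Sigma$. Along $\Gamma$ the differential of the lifts is then a section of a sum of negative line bundles, and so it vanishes.

Next fix a good $y$. The derivative at the marked point is given on $Y_0$ by sections $z_1,\dots,z_s$ of $\mathcal L$. Their zero scheme is nonempty, because $s\le r-1$. It is smooth of codimension $s$, because $H^0(c^*\mathcal F(-1))$ generates $c^*\mathcal F(-1)$. On $Y_1$ the derivative has further components $a\in H^0(\mathcal L)$, which vanish on this scheme by the previous paragraph.

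On the blow-up of this scheme, $a$ is thus a section of the pull-back of $\mathcal O_{\mathbb P^{s-1}}(1)$. The fibres over $\mathbb P^{s-1}$ are connected, being cut out in $\mathcal K_y$ by $s-1<r-1$ ample divisors, and the exceptional divisor contains a section. Hence $a$ is a linear combination of the $z_i$. So the map $c_1\mapsto c_1'(0)$ takes values in a fixed subspace of dimension $s$. The image of its differential is $T^+_y$. On the other hand $T^+$ has rank at least $s$, because $H^0(c_1^*\Omega^1)$ injects into $H^0(c_1^*\mathcal G^*)$. This proves the claim, and shows that this injection is bijective.

We can therefore iterate, and $\varphi$ lifts to each $Y_e$. At any point of $Y_0$ we obtain coordinates of which $n-s$ become $q$-th powers on $Y_e$. Take a point of $\mathcal U_y$ where $\varphi$ is quasi-finite. The primary ideal of its fibre is generated by $s$ elements modulo $\mathfrak m^q$, for every $q$. By Nakayama's lemma it is generated by $s$ elements. So $r\le s$, a contradiction.

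*Step 3: the leaves.* As $T^+$ has degree $r+1$ and receives a nonzero map from $\mathcal O(2)$, it is $\mathcal O(2)\oplus\mathcal O(1)^{r-1}$. For good $y$ the tangent map $\mathcal K_y\to\mathbb P(\mathcal F_y)$ is then étale, so $(\mathcal K_y,\mathcal L)\cong(\mathbb P^{r-1},\mathcal O(1))$. The same holds for every $y$ over $X^+$: the bundle $\mathcal L$ is ample of degree one with $h^0\ge r$, and this characterizes projective space [Go]. Contracting $\Sigma$ gives a map $\varphi\colon\mathbb P^r\to\bar Y$.

On a line through the vertex, $d\varphi$ identifies $H^0(T_{\mathbb P^r}(-1))$ with $H^0(\varphi^*T(-1))$, since these are the tangent spaces to the same space of pointed maps. So $d\varphi$ maps onto $T^+$, and its rank is everywhere equal to its rank at the vertex. Its kernel and cokernel are trivial on all lines through the vertex, and hence trivial. Every vector field on $\mathbb P^r$ has a zero, so the kernel vanishes.

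Thus $\varphi$ is unramified with trivial normal bundle. Its deformations are unobstructed, and form a $\mathbb P^r$-bundle $Y\to Z$ étale over $X$. The lines of the fibres belong to $\mathcal K$, so $Y$ is birational to $\bar Y$. By Zariski's main theorem it is an open subset of $\bar Y$, and it contains all the points over $X^+$. ∎

## 4. From webs to fibrations

**Definition 4.1.** A projective variety with a splitting is *standard* if it is a toric fibration over an ordinary abelian variety $A$ and every adapted valuation is *toric*, that is, trivial on $k(A)$ and monomial in the torus coordinates.

The finite étale covers of a toric fibration come from $A$. So those of a standard variety are standard.

**Lemma 4.1.** *For any splitting on a toric fibration $X\to A$ with fibre $F$, the map $U_X\to A$ is affine.*

*Proof.* Extend $\xi$ to a torsor inducing the Cox torsor of $F$. Over a small affine $A^\circ\subset A$, this torsor is the complement of a subset of codimension at least two in $A^\circ\times\mathbb A^N$, and $\xi$ extends across that subset. Let $\delta_i\in\operatorname{Pic}F$ be the degree of the variable $x_i$.

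Take a point of $A^\circ\times\mathbb A^N$ where $u\ne0$. Let $\mathcal C$ be the cone spanned by the degrees of the variables not vanishing there. Since $\xi(dx_i)$ is nonzero at this point, either $p\delta_i\in\mathcal C$, or $p\delta_i-\delta_j\in\mathcal C$ for some $j$. Iterating and passing to the limit gives $\delta_i\in\mathcal C$ for all $i$. So $\mathcal C$ contains the ample classes, and the point belongs to the torsor. Hence, over $A^\circ$, the set $U_X$ is the quotient of the affine variety $\{u\ne0\}$. ∎

**Theorem 4.2.** *Assume that every smooth projective variety of dimension $n-1$ with a splitting has a standard finite étale cover. Then, after a finite étale cover, $X$ contains an open subset $X^\circ\supset X^+$ which is a $\mathbb P^r$-bundle, with $r\ge1$.*

*Proof.* Start from the web of Proposition 3.1. Write $M=k(Y)$ and $K=k(Z)$, and let $\bar Y$ be the normalization of $X$ in $M$. We are free to replace $Z$ by a finite étale cover, and $X$ by a finite étale cover through which $\pi$ factors.

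It suffices to show that, after such replacements, *all leaves through a general point of $X$ have the same image*. Indeed, a leaf is étale over the normalization of its image, and hence isomorphic to it, since $\chi(\mathcal O_{\mathbb P^r})=1$. So the lines through a general point form a connected family, and Proposition 3.1 gives a web of degree one.

We always arrange that $\pi$ factors through no nontrivial finite étale cover of $X$. By purity of the branch locus:

(4.1) *$\operatorname{Gal}(L^s/L)$ is generated by $\operatorname{Gal}(L^s/M)$ and the inertia groups over the adapted divisors of $X$.*

These inertia groups act trivially on fixed forms, on $X$ and on torsors over $X$. So any fixed form, or space of fixed forms, defined over $M$ is defined over $L$. In particular $\Omega^1_Z$ descends to a saturated $\xi$-stable subsheaf $\mathcal N\subset\Omega^1_X$. Let $G\le\Delta_X$ be the divisor of $\det(\xi|_{\mathcal N})$. Then $\pi^*G$ is the pull-back of $\Delta_Z$.

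Let $\mathcal D$ be the union of the adapted divisors of $X$, and $\mathcal H$ the union of the components of $\pi^{-1}\mathcal D$ dominating $Z$.

*Step 1: the case $\mathcal H=\emptyset$.* A general line of a general leaf maps into $X^+\setminus G$. Its other lifts to $Y$ map into $U_Z$. Now $U_Z$ contains no complete rational curve, since $\Omega^1\cong F^*\Omega^1$ would be trivial on its normalization. So these lifts lie in leaves, and we are done.

From now on $\mathcal H\ne\emptyset$. Since $(p-1)\mathcal H\le\Delta_{Y/Z}$, the divisor $\mathcal H$ cuts a reduced divisor on every leaf. By Remark 2.1(c) this is a union of hyperplanes. After a finite étale cover of $Z$, we have $\mathcal H=\bigcup H_i$, where the $H_i$ are hyperplane subbundles.

Each $H_i$ is étale over the normalization $\tilde D_i$ of an adapted divisor $D_i$. By Proposition 2.2 and our assumption, $\tilde D_i$ has a standard cover $D_i'\to A_i$. After further replacements of $Z$, $X$ and $D'_i$, we may assume that each $H_i\to\tilde D_i$ lifts to $D_i'$, and that (4.1) holds. The map $H_i\to A_i$ factors through $Z$. In Steps 2 and 3 we fix $i$ and drop it from the notation.

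*Step 2: the map $U_Z\to A$ is affine.* By Remark 2.1(a) we can view $U_{\tilde D}$ as a subset of $D$. Near a point $x$ of it, the fixed forms in $\mathcal N$ span a subbundle of $\Omega^1(\log D)$. Their residues vanish, because they are regular along $H$. So $\mathcal N$ is a subbundle of $\Omega_X^1$ near $x$, and has a complement with basis
$$dz_1,\dots,dz_r,\qquad\text{where }D=\{z_1=0\}.\tag{4.2}$$

Let $y$ be a point over $x$, in the closure of $H$, at which $\bar Y\to X$ is étale. We claim that $y\in Y$. Near $y$ the complement of $Y$ has codimension at least two. So the Hasse derivatives $\partial^{[I]}$ of $M/K$ with respect to $z$, which are regular on $Y$, are regular at $y$.

Take an arc with parameter $s$, centred at $y$ and with generic point in $H$. Composing it with $g\mapsto\sum\partial^{[I]}(g)T^I$ gives a map $\operatorname{Spec}k[[s,T]]\to\bar Y$ whose projection to $Z$ does not depend on $T$. The generic point of $\{s=0\}$ goes to $Y$, since there $z_1=T_1\ne0$. So the projection of the arc has a limit in $Z$. As $Y\to Z$ is proper, $y\in Y$.

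The étale locus of a finite map from a normal variety to a smooth one is affine over the source [St]. By the claim, $U_H\to U_{\tilde D}$ is therefore affine. By Lemma 4.1, so is $U_H\to A$.

Let $f\colon H\to Z$ be the projection. Over $U_Z$ the inclusion $\mathcal O_Z\to f_*\mathcal O(m\Delta_H)$ splits. Indeed, take $e$ as in (1.2). For a section $g$, the map $b\mapsto\sigma^e(gb)$ belongs to $\operatorname{Hom}(F^e_*\mathcal O_Z,\mathcal O_Z)$. So it equals $\sigma^e(g'\,\cdot)$ for a unique $g'\in\mathcal O_Z$, and $g\mapsto g'$ is a retraction. Over an affine open subset of $A$, every coherent $H^1$ class on $U_Z$ dies on $U_H$. It then dies after twisting by $m\Delta_H$ for large $m$, so it is zero. Serre's criterion concludes this step.

*Step 3: $A$ is the Albanese variety of $X$.* Choose a finitely generated group $\Gamma$ of divisors of degree zero on the lines of the leaves. We require that it contain the components of $G$ and the prime divisors missing $\pi(Y)$, and that it map onto the classes of degree zero in $\mathrm{NS}(X)$. Let $\mathcal T=\operatorname{Spec}_X\bigoplus_{B\in\Gamma}\mathcal O(B)$. This torsor is trivial on the leaves, so $Y\times_X\mathcal T$ is a $\mathbb P^r$-bundle over a torsor $\hat Z\to Z$.

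Suppose that $\operatorname{Pic}^0X\to\operatorname{Pic}^0A$ is not onto. Let $\Gamma'\subset\operatorname{Pic}D'$ be the image of $\Gamma+\operatorname{Pic}^0X$. Since $A$ is ordinary and $\Gamma$ is finitely generated, there is $P\in\operatorname{Pic}^0A\setminus\Gamma'$ with $P^p\in\Gamma'$. Changing $P$ by an element of $\operatorname{Pic}^0X$, we may assume that $P^p$ comes from $\Gamma$.

The resulting trivialization of $P^p$ on $D'\times_X\mathcal T$ defines a regular invariant logarithmic form $\alpha$. It is fixed, because $\xi\alpha-\alpha\in H^0(D',B^1)=0$. Its pull-back to $H\times_X\mathcal T$ comes from $\hat Z$. By (4.1), $\alpha$ is then the restriction of a rational fixed form $d\log g$ on $\mathcal T$, regular over $\pi(Y)$.

We can take $g$ homogeneous, and a unit along $D$. Then $\operatorname{div}g=pB+\sum a_jE_j$, where $p\nmid a_j$ and the $E_j$ miss $\pi(Y)$. In particular $B$ has degree zero on lines, and the $E_j$ are adapted. As $\alpha$ has no poles, Remark 2.1(b) shows that the $E_j$ miss $D$. Hence $P^{\pm1}$ and $\mathcal O(B)$ agree on $D'\times_X\mathcal T$. So $P\in\Gamma'$, a contradiction.

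Thus $A\to\operatorname{Alb}X$ is finite. It is onto, because the Albanese map contracts the leaves. Its étale part is trivial, because $\pi$ factors through no nontrivial étale cover. So $k(A)\subset M$ is purely inseparable over a subfield of $L$. Therefore $k(A)\subset L$, and $A=\operatorname{Alb}X$.

Put $V=X\setminus(G\cup\mathcal D)$. Its preimage in $Y$ is $Y|_{U_Z}\setminus\mathcal H$, which is affine over $A$ by Step 2. The complement of this set in $\bar Y\times_XV$ has codimension at least two, so it is empty. Thus $\pi$ is finite étale over $V$, and $V\to A$ is affine. Fix a dense affine $A^\circ\subset A$. Over $A^\circ$ there is then a regular function $h$ on $\pi^{-1}V$ with
$$\operatorname{Tr}_{M/L}h=1.\tag{4.3}$$

*Step 4: common first integrals.* Let $\Lambda_1$ be the space of fixed forms of $\hat Z$. By (4.1) it is a Galois module over $L$. The elements of $R_0=H^0(\mathcal T,\mathcal O)$ are constant on leaves. For $g\in R_0$ we have $\xi(dg)-g^{p-1}dg\in dR_0$, because $d\colon F_*\mathcal O\to B^1$ splits. So the span of $dR_0$ is $\xi$-stable, and corresponds to a submodule $\Lambda_0\subset\Lambda_1$.

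We claim that $\Lambda_1/\Lambda_0$ is unramified along every prime divisor of $X$. This is clear for adapted divisors and for divisors not contained in $G$. A component of $G$ has an equation $s\in R_0$. At its generic point, the saturation of the span of $dR_0$ is the conormal bundle of a $p$-closed foliation. So it has a basis $ds,dt_2,\dots,dt_j$, which we complete by $dx_1,\dots,dx_l$.

The determinant of $\xi$ on the quotient is $\prod x_i^{p-1}$ plus a sum of derivatives with respect to the $x_i$. The operator $\prod\partial_{x_i}^{p-1}$ sends it to $\pm1$, so it is not divisible by $s$. This proves the claim. By purity, $\Lambda_1/\Lambda_0$ becomes trivial on a finite étale cover of $X$.

*Step 5: passing from order $q$ to order $pq$.* We now pull everything back to $\mathcal T$, keeping the notation $X,Y,Z,L,M,K$. The objects constructed below are torus invariant. Put
$$Y_e=Y\times_ZZ^{1/q},\qquad M_e=MK^{1/q}.$$
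We shall prove by induction that $M_e=M\otimes_LL_e$ for a subfield $L_e\subset L^{1/q}$.

This will finish the proof. Indeed, every conjugate over $L$ of an element of $K$ will then lie in $(L^s)^qK$ for all $q$. It will be killed by all Hasse derivatives over $K$, and so be algebraic over $K$. This says that the leaves through a general point have the same image.

The case $e=1$ is the descent of $\Omega^1_Z$. Assume the assertion for some $e\ge1$. We have
$$\Omega^1_{Y_e}=\mathcal E\oplus\Omega^1_{Z^{1/q}},$$
where $\mathcal E$ is the image of $\Omega^1_Y$, isomorphic to the relative cotangent bundle. The summand $\mathcal E$ is defined over $L_e$. We must show that the second summand is too, since it determines $M_{e+1}$.

For $\alpha=d\log t\in\Lambda_1$, put $\alpha_e=d\log t^{1/q}$. The class of $\alpha_e$ modulo $\mathcal E$ is detected by its image $\alpha^{1/q}$ over $(L^s)^{1/q}$, so it depends Galois-equivariantly on $\alpha$. The obstruction to descent is the cocycle
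$$a_\gamma(\alpha)=\gamma\bigl((\gamma^{-1}\alpha)_e\bigr)-\alpha_e\in\mathcal E,\qquad\gamma\in\operatorname{Gal}(L^s/L).$$

The splittings of $Y$ and of $Z^{1/q}$ define a splitting of $Y_e$, for which the pull-backs of the $H_i$ are adapted. Let $\tau_e$ be its operator. It fixes $a_\gamma(\alpha)$, which is a logarithmic form. On $\mathcal E$ it is determined by the fixed forms of $\mathcal E$ and by the fixed form of top degree. The latter depends on the $\alpha_e$ only modulo $\mathcal E$. So $\tau_e|_{\mathcal E}$ is Galois-equivariant.

Let $\Pi$ be the projector onto $\mathcal E$. By (4.3), $\Pi_0=\operatorname{Tr}(h\Pi)$ is a projector onto $\mathcal E$ defined over $L_e$. For $m\ge0$ set
$$\beta(\alpha)=\tau_e^m\,\Pi_0(\alpha_e),\qquad S(\alpha)=\alpha_e-\beta(\alpha).$$
Since $\tau_e^m\Pi_0$ is equivariant and fixes the $a_\gamma(\alpha)$, the map $S$ is equivariant. *It remains to show that $\beta$ is equivariant for large $m$.*

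For $t\in R_0$ we have $t^{1/q}\in L_e$, and so $\Pi_0(dt^{1/q})=0$. Hence $\beta$ factors through $\Lambda_1/\Lambda_0$. The form $\beta(\alpha)$ is regular over the part of $V$ lying above $A^\circ$. For large $m$ it has logarithmic poles along the $H_i$, by Lemma 2.1(ii). By Remark 2.1(c) its residues on the generic leaf are constant. So, if $x_i$ is a linear equation of $H_i$,
$$\beta(\alpha)=\sum_i\rho_i\,d\log x_i,\qquad\sum_i\rho_i=0,\tag{4.4}$$
with $\rho_i$ constant along the leaves. The relative forms $d\log(x_i/x_j)$ are fixed, since $\xi-1$ sends them to regular forms on $\mathbb P^r$. So increasing $m$ by one replaces $\rho_i^q$ by $\sigma(\rho_i^q)$.

Let $X_e$ be the normalization of $X$ in $L_e$. Then $-\rho_i$ is the residue of $S(\alpha)$ along the divisor of $X_e$ over $D_i$. By Step 4 and torus invariance, $\rho_i^q$ is a rational function on a finite étale cover of $D_i'$. We claim that it is regular over every point $x\in U_{\tilde D_i}$ lying above $A^\circ$.

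Take $z$ as in (4.2). By induction the operators $\partial^{[I]}$ with all $I_j<q$ preserve $L$. Near $x$ they are regular in codimension one, and hence regular. Complete $z$ to a coordinate system by functions $y_j$, and put $t_j=\sum_I(-z)^I\partial^{[I]}y_j$, summing over these $I$. The $t_j$ are constants for these operators, and $(z,t)$ is a coordinate system. So $X_e$ is smooth over $x$, with coordinates $(z,t^{1/q})$. The form $S(\alpha)$ is regular off $\{z_1=0\}$ and has a logarithmic pole there. Its residue is therefore regular, as claimed.

By (1.2), after increasing $m$ the function $\rho_i^q$ has no poles over $A^\circ$. It thus comes from a finite étale cover of $A$. Now (4.4) shows that $\beta$ is invariant under the inertia groups over adapted divisors. It is invariant under $\operatorname{Gal}(L^s/M)$ by construction. By (4.1) it is equivariant. ∎

## 5. Adapted coordinates on the fibres

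In this section $X^\circ\subset X$ is an open subset which is a $\mathbb P^r$-bundle over $Z$, and all prime divisors in $X\setminus X^\circ$ are adapted. Put $K=k(Z)$. We shall use the following condition.

(H) *Some line bundle on $X$ has degree $d$ prime to $p$ on the lines of the fibres.*

**Lemma 5.1.** *Assume (H), and let $v$ be an adapted valuation of $L$. Over a suitable algebraically closed valued extension of $K$, the generic fibre has homogeneous coordinates whose Gauss valuation restricts to $v$, and in which its splitting has integral coefficients.*

*Proof.* If $v$ is trivial on $K$, replace $X$ by $X\times\mathbb P^1$, with $d\log t$ fixed, and extend $v$ monomially by $v(t)=1$. So we may assume that $v$ is nontrivial on $K$.

Let $K'$ be the algebraic closure of $K$ in $L^{sh}$. Choose a basis of $\Lambda$ consisting of the fixed forms $d\log t_i$ of the base, with $t_i\in K'$, and of $d\log y_1,\dots,d\log y_r$. The derivations $\theta_1,\dots,\theta_r$ dual to the $d\log y_j$ extend $\bar K$-linearly to $\mathbb L=L^{sh}\bar K$.

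They still satisfy $|\theta_jg|\le|g|$. On $L^{sh}K'^{1/q}$ this holds because the $t^{I/q}$ are orthogonal over $L^{sh}$. For a finite extension of the perfect closure of $K'$, take high $p$-power roots of a basis and of its trace-dual basis. This gives a formula $g=\sum a_i\operatorname{Tr}(b_ig)$ with $|a_ib_i|$ arbitrarily close to $1$, and the inequality follows.

So the $y^J$, $0\le J_j<p$, are orthogonal over $\mathbb L^p$. Rescale the $y_j$ to have norm one. Their residues are then a $p$-basis of the residue field $\kappa$ of $\mathbb L$, and hence a separating transcendence basis over the residue field $\kappa_0$ of $\bar K$. In particular $\bigcap_q\kappa^q=\kappa_0$.

Let $R$ be the homogeneous coordinate ring of the geometric generic fibre, with the splitting of Lemma 1.1. Fix a linear form $x$ and give it norm one. Norm the differential forms by declaring $d\log x,d\log y_1,\dots,d\log y_r$ orthonormal. The space $R_1$ has an orthonormal basis; this follows from the Grauert–Remmert theorem that the Gauss-valued field $\bar K(y)$ is stable [BGR, 5.3.2].

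Let $w$ generate the line bundle in (H) at the centre of $v$. By Lemma 1.1 on $X$, the form $(\xi-1)\,d\log w$ is integral. Write $w=gx^d$ with $g\in\mathbb L$. By uniqueness in Lemma 1.1, and since $p\nmid d$, the form $(\xi-1)\,d\log x$ is integral too. Hence $\xi$, $\tau$ and exterior differentiation preserve the forms of norm at most one.

Let $M^i_m\subset\Omega^i_{\kappa(x)}$ consist of the reductions of the polynomial $i$-forms of degree $m$ and norm at most one, where $dx$ has degree one. These spaces are closed under products and differentiation. Using $\tau$, they are also closed under the Cartier operator on closed forms. Moreover
$$M^i_m=0\qquad\text{for }m<i.$$

Choose $x_1,\dots,x_s\in M^0_1$ with $\eta=dx_1\wedge\dots\wedge dx_s\ne0$ and $s$ maximal. Suppose that $g\in\kappa$ and $g\eta\in M^s_s$. Then $dg\wedge\eta\in M^{s+1}_s=0$, so $g=\sum_{0\le I_j<p}g_I^px^I$. We have
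$$g_I\eta=C(gx^{p-1-I}\eta)\in M^s_{s-|I|/p}.$$
Thus $g=g_0^p$, with $g_0\eta\in M^s_s$. Repeating the argument gives $g\in\kappa_0$.

For $x'\in M_1^0$, this applies to the coefficients in $dx'=\sum a_i\,dx_i$. Contracting with the Euler field gives $x'=\sum a_ix_i$, with constant $a_i$. Hence $s=r+1$.

So an orthonormal basis of $R_1$ has algebraically independent reductions and orthonormal differentials. The first fact says that the valuation is the Gauss valuation. The second then shows that $\xi$ has integral coefficients. ∎

**Proposition 5.2.** *Assume (H), or that $X^\circ=X$. After a finite étale cover, $X^\circ$ is the projectivization of a sum of line bundles on $Z$. In the corresponding coordinates $L=K(z_1,\dots,z_r)$, every adapted valuation is monomial:*
$$v\Bigl(\sum a_mz^m\Bigr)=\min v(a_mz^m),\qquad a_m\in K.$$

*Proof.* The splittings of $\mathbb P^r$ form an affine space $\mathbb S$, on which $\mathbf G=\mathrm{PGL}_{r+1}$ acts. Let $\mathcal P\to Z$ be the frame bundle. We have an equivariant map $\phi\colon\mathcal P\to\mathbb S$. An invariant function on $\mathbb S$ gives a regular function on $X^\circ$. By Lemma 5.1 it has no poles on $X$, so it is constant. Hence $\phi$ maps into a single reduced fibre $\Phi$ of $\mathbb S\to\mathbb S/\!/\mathbf G$.

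Let $\mathbf H$ be the identity component of the stabilizer scheme of a point in the closed orbit of $\Phi$. It preserves each fixed form. So the vector fields in its Lie algebra have the form $\sum a_j^p\theta_j$. The $p$-th power of such a field is $\sum a_j^{p^2}\theta_j$, so $\mathbf H$ contains no $\alpha_p$. A connected affine group scheme without $\alpha_p$ is diagonalizable [DG, IV §3]. The preimage of $\mathbf H$ in $\mathrm{GL}_{r+1}$ is commutative, because the commutator maps the connected group $\mathbf H$ to its étale character group. So $\mathbf H$ lies in a maximal torus $\mathbf T$.

Take the chosen point as origin of $\mathbb S$, and let $N$ be an $\mathbf H$-stable complement to the tangent space of its orbit. The map $W=\mathbf G\times^{\mathbf H}N\to\mathbb S$ is étale along $\mathbf G/\mathbf H$. Its étale locus is an invariant open subset of the normalization $\bar W$ of $\mathbb S$ in $k(W)$, and the orbit $\mathbf G/\mathbf H$ is closed in $\bar W$.

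The preimage of $\Phi$ in $\bar W$ is a disjoint union of finitely many fibres of $\bar W\to\bar W/\!/\mathbf G$. Let $\Phi'$ be the one containing $\mathbf G/\mathbf H$. Every orbit in $\Phi'$ has $\mathbf G/\mathbf H$ in its closure, so $\Phi'$ lies in the étale locus. Thus $\Phi'\to\Phi$ is finite étale, and there is an equivariant map $\Phi'\to\mathbf G/\mathbf T$. Pulling back by $\phi$, we get a finite étale cover $Z'\to Z$ over which $\mathcal P$ reduces to $\mathbf T$.

Let $v$ be a divisor in $X\setminus X^\circ$, and use the notation of the previous proof. Differentiation identifies $R_1\otimes\mathbb L$ with the space of $1$-forms of degree one on the cone. So the basis $d\log w,d\log y_1,\dots,d\log y_r$ defines a point of $\mathcal P(L^{sh})$. This basis is orthonormal, so it differs from the Gauss frame by an invertible integral matrix. Its image under $\phi$ therefore lies in $\Phi(\mathcal O_v^{sh})$, where $\Phi'$ splits. By purity, $X^\circ\times_ZZ'$ extends to a finite étale cover of $X$. We replace $X$ by a connected component of this cover. Then (H) holds in both cases.

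Finally, let $v$ be any adapted valuation. The Gauss frame of Lemma 5.1 gives an integral point of $\Phi$, hence of $\Phi'$, and hence of $\mathbf G/\mathbf T$. After an integral change of coordinates, this frame thus belongs to the $\mathbf T$-reduction. So $v$ is monomial. ∎

## 6. Linearization and proofs of the main results

**Theorem 6.1.** *Let $X$ be a smooth projective variety of dimension $n$ with a splitting. If $p\ge n$, or if every rational curve on $X$ is free, then $X$ has a standard finite étale cover.*

*Proof.* We argue by induction on $n$.

Suppose that $U_X=X$. The fixed forms trivialize $\Omega^1$ on a finite étale cover. A Frobenius split smooth projective variety with trivial tangent bundle has a finite étale cover which is an ordinary abelian variety [MS, Lemma 1.1 and Theorem 1]. There are no adapted valuations, because the fixed $n$-form is regular.

Suppose now that $U_X\ne X$. If all rational curves are free, then $X^+=X$, and the web of Proposition 3.1 is a finite étale cover. So we may assume that $X=X^\circ$ is a $\mathbb P^r$-bundle.

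If instead $p\ge n$, we obtain $X^\circ\to Z$ from Theorem 4.2 and the induction hypothesis. Condition (H) holds. Indeed, for $\dim Z\le1$, Tsen's theorem gives a line bundle of degree one. For $\dim Z\ge2$, the degree of $-K_X$ is $r+1\le n-1<p$.

In either case we may assume the conclusion of Proposition 5.2. It persists under the covers coming from $Z$.

The torus $\mathbf T$ acts on $X^\circ$. An ample divisor of $X$ is linearly equivalent to a divisor supported on the coordinate hyperplanes and on divisors not dominating $Z$. All of these have monomial valuations. So the section ring is graded by the characters of $\mathbf T$, and the action extends to $X$.

The closure $S$ of the section $\{z=0\}$ is a component of $X^{\mathbf T}$. It is therefore smooth and projective, with function field $K$. Its normal bundle is a sum $N_S=\bigoplus N_i$ of line bundles, with the weights of the $z_i$.

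Let $W$ be an invariant affine open set meeting $S$. Each weight space of $\mathcal O(W)$ maps isomorphically onto the corresponding weight space of the completion along $S$, which consists of the sections of a monomial in the $N_i^*$. So the union of these sets $W$ is the total space of $N_S$. In particular it retracts onto $S$, and the splitting of $K$ is regular on $S$. Moreover $T_S$ is a direct summand of $T_X|_S$, so $S$ inherits our hypothesis.

By induction $S$ has a standard finite étale cover. This cover is unramified at all valuations of $K$, so by purity it induces a finite étale cover of $X$. We may thus assume that $S$ is standard, with open torsor $P_S\to A$.

Each $N_i|_{P_S}$ comes from $A$. So the complement $P$ of the coordinate hyperplanes in $N_S|_{P_S}$ is a torus torsor over $A$, and it is open in $X$.

Every adapted valuation of $L$ is monomial over a valuation of $K$ which is trivial or adapted, by Lemma 2.1(iii). Hence it is toric for $P$. A prime divisor in $X\setminus P$ is adapted, or is a coordinate hyperplane, or lies in $N_S$ over a toric divisor of $S$. So these divisors $E_j$ are toric too.

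The map $P\to A$ extends to $X$. Over a small affine $A^\circ\subset A$, an ample divisor is linearly equivalent to $\sum a_jE_j$. Its section ring is then the tensor product of $\mathcal O(A^\circ)$ with the toric ring of the polytope $\{m:\operatorname{ord}_{E_j}\chi^m\ge-a_j\}$. Hence $X$ is a toric fibration over $A$, and it is standard. ∎

*Proof of Theorem 0.1.* Apply Theorem 6.1 to the splitting of Remark 1.1, and take a Galois closure. If $X$ is simply connected, the cover is trivial and $A$ is a point. If $X$ is Fano, then $X$ and its finite étale covers are Frobenius split, so they satisfy Kodaira vanishing and have $\chi(\mathcal O)=1$. Hence $X$ is simply connected. ∎

*Proof of Theorem 0.2.* As we have just seen, $X$ is simply connected. Take the web of Proposition 3.1. Statement (4.1) and the construction of $\mathcal N$ and $G$ use no induction hypothesis, so they apply.

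The divisor $G$ misses a general leaf. Since the Picard number is one, $G=0$. By purity and simple connectedness, $\mathcal N$ is then spanned by global regular forms $d\log g$. For such a form, $\operatorname{div}g=pB$ with $B$ numerically trivial. Kodaira vanishing gives $h^0(B)=\chi(B)=1$. So $B$ is principal, and $d\log g=0$.

Hence $\mathcal N=0$, and $Z$ is a point. Thus $\pi\colon\mathbb P^n\to X$ is finite étale, and so it is an isomorphism. ∎
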